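\documentclass[12pt]{elsarticle}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\begin{frontmatter}
\title{On Three-Dimensional Noetherian Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that Kaplansky's problem on the posets of prime ideals of Noetherian rings changes character in dimension three. The spectrum of a two-dimensional local domain records only a cardinal number. For excellent local domains containing $\Q$ of dimension at least three, with arbitrary singularities and residue field, we prove that every isomorphism of spectra comes from a unique isomorphism between the normalizations of the completions. We also answer a question of R. Wiegand and S. Wiegand: every Noetherian $T_1$ space of dimension at most two is the maximal ideal space of a Noetherian ring, and this fails in dimension three.
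\end{abstract}
\begin{keyword}
Noetherian spectra
\end{keyword}
\end{frontmatter}

\section{Introduction}

Kaplansky asked which partially ordered sets (posets) are spectra of commutative Noetherian rings; see the survey \cite{WW10}. The known answers in low dimension are combinatorial. Dimension one is treated in \cite{DL,Li}. S. Wiegand \cite{SW} classified the countable semi-local spectra of dimension two with one minimal node, and Colbert \cite{Col} extended this to several minimal nodes and to large cardinalities. In these theorems the poset retains almost nothing of the ring, and the residue fields are enlarged freely in the course of the proofs. Since every finite poset occurs as a saturated subset of a Noetherian spectrum \cite{Hei,CL}, one might hope to continue in the same way in dimension three.

Our main theorem shows that the opposite happens. For an excellent local domain $R$, let $R^\sharp$ be the completion of its normalization, or equivalently the normalization of its completion.

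\begin{thm}\label{MT}
Let $R$ and $S$ be excellent local domains containing $\Q$, with $\dim R\ge3$. For every isomorphism of posets $\Phi:\Spec R\to\Spec S$ there is exactly one ring isomorphism $\Psi:R^\sharp\to S^\sharp$ such that
$$\Phi(\mathfrak P\cap R)=\Psi(\mathfrak P)\cap S\quad\text{for all }\mathfrak P\in\Spec R^\sharp .$$
\end{thm}

\begin{cor}
Two complete normal local domains containing $\Q$, of dimension at least three, have isomorphic spectra only if they are isomorphic. The automorphism group of such a ring is the automorphism group of its poset of primes.
\end{cor}

For example, the spectrum of $k[x,y,z]_{(x,y,z)}$ determines the field $k$ of characteristic zero, whereas all countable two-dimensional local domains have the same spectrum. For any excellent $\Q$-algebra $R$, local or not, the theorem applies to $(R/Q)_P$ whenever $P/Q$ has height at least three. Thus a classification of three-dimensional semi-local spectra must contain a classification of fields and of normal threefold singularities.

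The bound on the dimension is optimal. The normalization is needed, as $k[[x^2,x^3,y,z]]$ shows. So is the completion: there are uncountable excellent regular local rings with the same spectrum as a countable excellent subring \cite{LM,LY}. In characteristic $p$ the statement fails for $k[[x,y,z]]\subset k[[x,y,z,w]]/(w^p-xy)$. We do not determine what survives in positive residue characteristic, or without excellence.

The closest earlier results concern varieties. Koll\'ar, Lieblich, Olsson and Sawin \cite{KLOS} showed that the Zariski topology determines a normal projective variety of characteristic zero in dimension at least four, in dimension three over finitely generated fields, and in dimension at least two over uncountable fields. Castle and O'Gorman \cite{CO} treated quasi-projective varieties over uncountable algebraically closed fields. These theorems do not apply to local rings. Moreover, the punctured spectrum of a three-dimensional local ring behaves like a \emph{surface}, and our field may be countable. Dimension three is the decisive case for us, and the local analysis in all higher dimensions is deduced from it.

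Our second theorem locates the same threshold for arbitrary Noetherian rings. R. Wiegand and S. Wiegand \cite{WW76} characterized the maximal ideal spaces of countable Noetherian rings. They are the Noetherian $T_1$ spaces with countably many closed sets in which the chains of irreducible closed sets through any given point have bounded length. Whether the countability can be removed was left open; see \cite{WW10}.

\begin{thm}\label{MAX}
Every nonempty Noetherian $T_1$ space of dimension at most two is the maximal ideal space of a regular Noetherian domain. There is a Noetherian $T_1$ space of dimension three that is not homeomorphic to a subspace of any Noetherian spectrum.
\end{thm}

Our approach to Theorem \ref{MT} is to detect the relation $h\in(f,g)$ in the poset. We ask when prescribed curves on two surfaces can be cut out by a single third surface. This idea, called linkage, is taken from \cite{KLOS}, and obstructions of this kind go back to R. Wiegand \cite{RW}. We use the infinitesimal part of the obstruction, which is unbounded when two surfaces are tangent. Section \ref{classes} proves a uniform Lefschetz lemma, and section \ref{linking} analyzes the obstruction. In section \ref{heighttwo} we recover the completed local rings at primes of height two, and in section \ref{proof} we assemble them. Section \ref{max} proves Theorem \ref{MAX} and is independent of the rest.

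\section{Basic Definitions and Notation}

Rings are commutative with unity. Until section \ref{max}, $(R,\m)$ is an excellent local domain containing $\Q$, of dimension $d\ge3$, with fraction field $K$ and normalization $A$. Then $A$ is semi-local, and contraction from $A$ to $R$ preserves heights. The completion $\widehat A=R^\sharp$ is a finite product of complete normal local domains, and radical ideals of $A$ stay radical in $\widehat A$.

A \emph{divisor} is a Weil divisor on $\Spec A$. We put $I_D=\{f\in K^\times:\dv f\ge D\}\cup\{0\}$. A prime of $R$ \emph{lies on} $D$ if it belongs to the image in $\Spec R$ of the support of $D$.

Fix a proper closed subset $\Delta\subset\Spec R$ containing the singular locus. A prime outside $\Delta$ is \emph{good}, and we identify it with the unique prime of $A$ above it. A divisor is \emph{admissible} if its components are good. The \emph{bad primes} of an admissible divisor $D$ are the height two primes in $\Delta$ that lie on $D$. They are finite in number.

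``For general $q$'' means for all but finitely many $q\in\Q$. A $\Q$-vector space is not a finite union of proper subspaces. In particular, a fractional ideal that is principal at finitely many given primes has an element generating it at all of them. We also use Chevalley's lemma: if $J_1\supseteq J_2\supseteq\cdots$ are ideals with intersection $J$ in a complete semi-local ring with Jacobson radical $\mathfrak r$, then for each $N$ we have $J_n\subseteq J+\mathfrak r^N$ for large $n$.

\section{Divisor Classes and a Lefschetz Lemma}\label{classes}

We begin with a simple Bertini lemma.

\begin{lem}\label{bertini}
Let $C$ be an excellent normal semi-local domain containing $\Q$. Let $a,b\in C$ be nonzero, and let $D$ be the largest divisor below both $\dv a$ and $\dv b$. For general $q$, the divisor $\dv(a+qb)-D$ is reduced and has no component in a prescribed finite set.
\end{lem}

\begin{proof}
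A given prime is a component of $\dv(a+qb)-D$ for at most one $q$. It remains to treat the primes not containing $ab$, and we may assume that $C$ is complete and local, with coefficient field $k$. Put $\varphi=a/b$. If $\varphi$ is algebraic over $k$, then $\varphi+q$ is a unit for general $q$. Otherwise, as $C$ is finite over a power series ring over $k$, some derivation $\partial$ of $C$ has $\partial\varphi\neq0$. A multiple zero of $\varphi+q$ is one of the finitely many zeros of $\partial\varphi$, and each of these is a zero of $\varphi+q$ for at most one $q$.
\end{proof}

For a finite $A$-module $M$, define
$$\Gamma(M)=\varinjlim H^0(\Spec A\setminus V(\mathfrak b),M),\qquad \Ob(M)=\varinjlim H^2_{\mathfrak b}(M),$$
where $\mathfrak b$ runs over the ideals of height at least three. If $I$ is divisorial, then $\Gamma(I)=I$. So for $0\ne f\in A$ there is an exact sequence
\begin{equation}\label{ob}
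I\longrightarrow\Gamma(I/fI)\longrightarrow\Ob(I).
\end{equation}
The module $I/fI$ embeds in the sum of its localizations at the height one primes containing $f$. An element of that sum belongs to $\Gamma(I/fI)$ iff it comes from $(I/fI)_{\mathfrak q}$ at each height two prime $\mathfrak q\ni f$.

Item 1 below is a form of the familiar uniform annihilation of local cohomology; compare \cite{HH}.

\begin{lem}\label{ann}
Let $\mathfrak d$ be the annihilator of $\Ob(A)$.
\begin{enumerate}
\item[1] The ideal $\mathfrak d$ lies in no prime at which $A$ is Cohen--Macaulay. In particular it lies in no prime of height at most two.
\item[2] If $I$ is divisorial, then $\mathfrak d\,II^{-1}$ kills $\Ob(I)$.
\item[3] There are a subgroup $\Cl^0\subseteq\Cl(A)$ with finitely generated quotient, and an ideal $\mathfrak c$ lying in no regular prime, such that $\mathfrak c$ kills $\Ob(I)$ whenever the class of $I$ is in $\Cl^0$.
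\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Item 1:} Let $C$ be the completion of $A$ at a maximal ideal. Write $C$ as the quotient of a regular local ring $C_0$ by a prime of height $h$. The modules $\Ext^j_{C_0}(C,C_0)$ with $j>h$ are supported on the non-Cohen--Macaulay locus of $C$, which is the preimage of that of $A$. Let $\mathfrak b_0$ be the preimage of $\mathfrak bC$ in $C_0$. Then
$$R\Gamma_{\mathfrak b}(C)=R\Hom_{C_0}\bigl(R\Hom_{C_0}(C,C_0),R\Gamma_{\mathfrak b_0}(C_0)\bigr),$$
and $R\Gamma_{\mathfrak b_0}(C_0)$ lives in degrees $\ge h+3$. So $\Ext^h$ contributes only in degrees $\ge3$. Hence $H^2_{\mathfrak b}(C)$ is killed by the product of the annihilators of the $\Ext^j$ with $j>h$, independently of $\mathfrak b$.

\textbf{Item 2:} If $s\in I$ and $t\in I^{-1}$, then multiplication by $st$ on $I$ factors through $A$.

\textbf{Item 3:} By \cite[Theorem 1.1]{Tem}, there is an ideal $\mathfrak a$, lying in no regular prime, whose blow-up $Y$ is regular. Put $\cO(1)=\mathfrak a\cO_Y$. Let $\Pic^0$ be the group of line bundles of degree zero on all curves in the closed fibers of $Y$. By the theorem of the base and Fujita vanishing over Noetherian rings \cite[Theorems 1.4 and 1.5]{Kee}, the group $\Pic(Y)/\Pic^0$ is finitely generated, and there is $m_0$ such that
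$$H^i(Y,L(m))=0\quad\text{for all }i>0,\ m\ge m_0,\ L\in\Pic^0.$$
Let $\Cl^0$ be the image of $\Pic^0$ under the surjection $\Pic(Y)\to\Cl(A)$.

Take $L\in\Pic^0$ and $m=m_0+d$. The closed fibers have dimension less than $d$. By Castelnuovo--Mumford regularity $L(m)$ is globally generated, hence generated by $d$ sections $s_1,\dots,s_d$. Twist their Koszul complex by $\cO(N)$, where $N=m_0+dm$. No term has higher cohomology, so
$$\mathfrak a^N\subseteq H^0(\cO(N))=\textstyle\sum_i s_iH^0(L^{-1}(N-m)).$$
Restricting to the regular locus of $A$ gives $\mathfrak a^N\subseteq II^{-1}$, where $I$ represents the class of $L$. Take $\mathfrak c=\mathfrak d\mathfrak a^N$.
\end{proof}

\begin{defn}
Let $0\ne f\in A$. A divisor $D$ is \emph{trivial along} $f$ if it has no component in common with $\dv f$, and at each height two prime $\mathfrak q\ni f$ it has a local equation $\varphi$ such that $\ord_P(\varphi-1)\ge\ord_Pf$ for all height one $P$ with $f\in P\subset\mathfrak q$.
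\end{defn}

The next argument is in the style of \cite{SGA2}.

\begin{lem}\label{lef}
Let $g\neq0$ lie in the Jacobson radical of $A$, and let $e\ne0$ kill $\Ob(I_D)$. If $D$ is trivial along $ge$, then $D=\dv s$ for some $s\in K$ such that $\ord_P(s-1)\ge\ord_Pg$ for all height one $P\ni g$.
\end{lem}

\begin{proof}
Put $I=I_D$. By hypothesis the element $1$ defines $\tau\in\Gamma(I/geI)$, and $\tau$ is a generator at each height two prime containing $ge$. In (\ref{ob}), the obstruction of the image of $\tau$ in $\Gamma(I/gI)$ is $e$ times the obstruction of $\tau$, so it is zero. That image therefore comes from some $s\in I$. No component of the effective divisor $\dv s-D$ is contained in a height two prime containing $g$. But every height one prime is contained in such a prime. Hence $\dv s=D$.
\end{proof}

\section{Linking Divisors in Dimension Three}\label{linking}

In this section $d=3$, and a \emph{curve} is a height two prime of $R$. For effective admissible divisors, $D_1\cap D_2$ denotes the set of curves lying on both. Fix a good curve $\gamma$ and squarefree nonunits $F_0,F,G$ of $R_\gamma$, with $F$ and $G$ coprime. They define reduced admissible divisors $Z_0,Z,W$, all of whose components are contained in $\gamma$.

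\begin{defn}
Let $T$ be a finite set of curves with $\gamma\notin T$, and let $H$ be an effective admissible divisor. A \emph{$T$-link} of $H$ is an effective admissible divisor $H^*$ such that
$$H^*\cap Z\subseteq T\quad\text{and}\quad(H^*\cap W)\setminus T=(H\cap W)\setminus T.$$
It is \emph{exact} if every curve $p\notin T$ on $W$ is good and satisfies $(I_{H^*}+I_W)R_p=(I_H+I_W)R_p$.
\end{defn}

Both notions persist when $T$ is enlarged. Being a $T$-link depends only on the poset. We show that links exist when $F_0\in(F,G)$ and are obstructed otherwise.

\begin{prop}\label{exist}
Suppose $F_0\in(F,G)R_\gamma$. There are an effective admissible divisor $E$ on which $\gamma$ does not lie, and a finite set $\Sigma$ of curves, with the following property. For every finite set $T_0$ of curves disjoint from $\Sigma$, there is $T$ such that every effective admissible $H$ with $H\cap(Z_0+E)\subseteq T_0$ has an exact $T$-link.
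\end{prop}

\begin{proof}
After multiplying by units of $R_\gamma$, we may assume that $F,G\in A$ lie in no common height one prime and that $F_0\in\m(F,G)A$. Choose $g_1\in\gamma(F,G)I_{Z_0}$ so that $Z_0$ is the largest divisor below $\dv F_0$ and $\dv g_1$. By Lemma \ref{bertini}, for general $q$ the element $g=F_0+qg_1$ has a reduced admissible divisor. It lies in $\m(F,G)A$ and generates $F_0R_\gamma$. Similarly, apply the lemma to an element of $\mathfrak c$ that is a unit at $\gamma$ and a coprime element of $\gamma\mathfrak c$. This gives $e\in\mathfrak c$, a unit at $\gamma$, such that $Y=\dv(ge)$ is reduced and admissible. Write $Y=Z_0+E$. Let $\Sigma$ consist of $\gamma$, the bad primes of $Y$, and the finitely many good curves on $Y$ at which $A/(ge)$ is singular. Discarding curves not on $Y$, we may assume that $T_0$ lies on $Y$.

Let $\mathcal H$ be the set of effective admissible $H$ with $H\cap Y\subseteq T_0$. For $p\in T_0$ the ring $R_p/(ge)$ is a discrete valuation ring. Taking the orders of local equations of $H$ in these rings, together with the class of $H$, gives an additive map
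$$\mathcal H\longrightarrow\mathbb Z^{T_0}\times\Cl(A)/\Cl^0 .$$
The target is finitely generated. So there are $H_1,\dots,H_r\in\mathcal H$ whose images generate the same subgroup as the image of $\mathcal H$. Choose $b\in\m\setminus\gamma$ vanishing on $\Delta$ and on all the $H_j$. Then $R[1/b]=A[1/b]$. Let $T$ be the finite set of curves on $Z+W$ that contain $b$.

Given $H\in\mathcal H$, choose integers $a_j$ so that $D=H-\sum a_jH_j$ has image zero. Then $D$ is trivial along $ge$ and its class lies in $\Cl^0$. By Lemma \ref{lef}, $D=\dv s$, where $s\in R[1/b]$ and $s-1\in gR[1/b]$. Write $s=1+\alpha F+\beta G$ with $\alpha,\beta\in R[1/b]$, and put
$$h=1+\alpha F=s-\beta G.$$
Let $H^*$ be the closure of the divisor of $h$ on $\Spec R[1/b]$. On this open set $h$ is a unit along $Z$, and it agrees along $W$ with the equation $s$ of $H$. So $H^*$ is an exact $T$-link of $H$.
\end{proof}

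For the converse we pass to a small analytic neighborhood of $\gamma$, on which every divisor is principal.

\begin{lem}\label{chart}
Let $b\in\m\setminus\gamma$ vanish on $\Delta$. There are a field $k$ of characteristic zero and a local homomorphism $R\to\cO=k[[t,x,y]]$ such that:
\begin{enumerate}
\item[1] $b$ is a unit in $\cT=\cO[1/t]$, and $R[1/b]\to\cT$ is flat with reduced fibers;
\item[2] $R_\gamma\to\cT_{(x,y)}$ is local, and $\gamma$ generates the maximal ideal of $\cT_{(x,y)}$.
\end{enumerate}
\end{lem}

\begin{proof}
Resolve the singularities of $\Spec R$ \cite{Tem}, and blow up closed points until the strict transform of $V(\gamma)$ is regular. The local ring $R_1$ at a closed point of this transform is regular. It has parameters $t,x,y$ such that $(R_1)_{(x,y)}=R_\gamma$. For large $N$, replace $R_1$ by the localization of $R_1[x/t^N,y/t^N]$ at $(t,x/t^N,y/t^N)$. Then $b$ becomes a unit times a positive power of $t$, and every local ring of $R_1[1/t]$ is a local ring of $R[1/b]$. Take $\cO=\widehat{R_1}$ and use excellence.
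\end{proof}

\begin{prop}\label{obstruct}
Suppose $F_0\notin(F,G)R_\gamma$. Let $E$ be an effective admissible divisor on which $\gamma$ does not lie, and let $\Sigma$ be a finite set of curves. There are a finite set $T_0$ of curves disjoint from $\Sigma\cup\{\gamma\}$, and effective admissible divisors $H_1,H_2,\dots$ with $H_n\cap(Z_0+E)\subseteq T_0$, such that for every $T$:
\begin{enumerate}
\item[1] only finitely many $H_n$ have an exact $T$-link;
\item[2] if $G\notin\gamma^2R_\gamma$, then only finitely many $H_n$ have a $T$-link.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $c\in\m$ outside $\gamma$, the curves in $\Sigma$, the components of $Z_0+E$, and the height one primes in $\Delta$. Choose $f\in R$ that vanishes on $\Delta$ and on $Z_0+E$ and generates $F_0R_\gamma$. Put $h_n=c^n+f$ and $H_n=\dv h_n$. Let $T_0$ be the set of curves on $Z_0+E$ containing $c$.

Fix $T$. We may assume $F,G\in R$. Choose a multiple $b\notin\gamma$ of $c$ that vanishes on $\Delta$ and $T$, and such that $F$ and $G$ define $Z$ and $W$ on $\Spec R[1/b]$. Apply Lemma \ref{chart}. Then $c$ is a unit of $\cO$ times $t^m$ for some $m\ge1$, and $\cT/(F)$ and $\cT/(G)$ are reduced.

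The ring $\cA=\cT_{(x,y)}/(F,G)$ is a finite-dimensional local algebra over $k((t))$, with residue field $k((t))$. By faithful flatness $f\ne0$ in $\cA$. The image $\Lambda$ of $\cO$ in $\cA$ is a finite $k[[t]]$-module that spans $\cA$. Call a subset of $\cA$ \emph{bounded} if it lies in some $t^{-N}\Lambda$. For a unit $u\in\cA$ with residue $u_0$, put
$$\lambda(u)=\log(u/u_0).$$
This is a finite sum, and $\lambda$ is a homomorphism to the additive group of $\cA$. If $u$ and $u^{-1}$ range over bounded sets, then so does $\lambda(u)$.

We claim that \emph{$\lambda$ is bounded on the units of $\cT/(F)$, and on those of $\cT/(G)$.} Let $C$ be the image of $\cO$ in $\cT/(F)$. It is complete and reduced, so its normalization $\widetilde C$ is finite. The orders at the height one primes of $\widetilde C$ containing $t$ map $C[1/t]^\times$ to a finitely generated group. The kernel lies in $\widetilde C\cap C[1/t]$, which is contained in some $t^{-N}C$. So $\lambda$ is bounded on the kernel, and the claim follows. The same proof applies to $G$.

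Suppose $H^*$ is a $T$-link of $H_n$. Since $R[1/b]$ is regular and $\cT$ is factorial, $I_{H^*}\cT=(h)$ for some $h$. The condition $H^*\cap Z\subseteq T$ makes $h$ a unit modulo $F$. Hence $\lambda(h)$ lies in a bounded set that does not depend on $n$.

\textbf{Item 1:} If the link is exact, then $(h,G)=(h_n,G)$ in $\cT$. As $h_n$ is a nonzerodivisor modulo $G$, the two elements differ by a unit of $\cT/(G)$. By the claim,
$$\log(1+f/c^n)=\lambda(h_n)-\lambda(c^n)$$
lies in a fixed bounded set. Exponentiating, so does $f/c^n$. Since $f\neq0$ in $\cA$, this happens for only finitely many $n$.

\textbf{Item 2:} Now we know only that $(h,G)$ and $(h_n,G)$ have the same radical in $\cT$. The linear part of $G$ in $x,y$ is nonzero. After substituting $t^Nx,t^Ny$ for $x,y$ and dividing $G$ by a power of $t$, we can solve $G=0$ for one of the variables, say $x$. This gives a $k[[t]]$-algebra map $\rho:\cO\to k[[t,y]]$ that kills $G$ and induces $\cA\cong k((t))[y]/(y^i)$. Bounded sets are then the sets with bounded coefficients. After one more substitution $y\mapsto t^Ny$, we may assume that $\rho(f)$ is a unit times $t^ry^\ell$. Here $1\le\ell<i$, because $f$ is a nonzero nonunit of $\cA$.

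Let $v$ be the $t$-adic valuation on the algebraic closure of $k((t))$, and let $n$ be large. By Weierstrass preparation, $\rho(h_n)$ is a unit of $k[[t,y]][1/t]$ times a distinguished polynomial of degree $\ell$. All roots $\alpha$ of this polynomial have $v(\alpha)=(mn-r)/\ell$. Therefore
$$\rho(h)=u\prod_\alpha(1-y/\alpha)^{a_\alpha},$$
where $\alpha$ runs over the distinct roots, the $a_\alpha$ are positive integers, and $u$ is a unit of $k[[t,y]][1/t]$. Both $\lambda(h)$ and $\lambda(u)$ are bounded independently of $n$. Comparing coefficients of $y^j$ gives a constant $N_0$, independent of $n$, such that
$$v\Bigl(\sum_\alpha a_\alpha\alpha^{-j}\Bigr)\ge-N_0\qquad(1\le j\le\ell).$$
Fix a root $\alpha_0$, and let $\beta_\alpha\ne0$ be the residue of $\alpha_0/\alpha$. Once $v(\alpha_0)>N_0$, we get $\sum a_\alpha\beta_\alpha^j=0$ for $1\le j\le\ell$. The $\beta_\alpha$ take at most $\ell$ values. Collecting equal values leaves positive integer coefficients, which are nonzero in $k$. This contradicts the nonvanishing of the Vandermonde determinant.
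\end{proof}

\section{Recovering the Local Rings of Height Two}\label{heighttwo}

From now on $\Phi$ is as in Theorem \ref{MT}, $d\ge3$ is arbitrary, and $B$ is the normalization of $S$. The map $\Phi$ is a homeomorphism and preserves heights. We write $P'$ for $\Phi(P)$. Let $\Delta$ be the set of $P$ such that $R_P$ or $S_{P'}$ is singular, and use $\Delta'$ for $S$. Then $\Phi$ carries each admissible divisor $D$ to an admissible divisor $D'$ with the same coefficients.

If $p$ is good of height two, then $R_p$ and $S_{p'}$ are factorial. So $\Phi$ gives a multiplicative bijection between their principal ideals. For $f\in R_p$, we let $f'$ denote a generator of the ideal corresponding to $(f)$, with $0'=0$.

\begin{thm}\label{member}
Let $p$ be good of height two, and let $f,g,h\in R_p$. Then $h\in(f,g)$ iff $h'\in(f',g')$.
\end{thm}

\begin{proof}
Localizing at a height three prime containing $p$, we may assume $d=3$. By symmetry it suffices to prove one implication. Steps 1--3 are proved for all good curves at once.

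\textbf{Step 1:} \emph{Let $F_0,F,G$ be squarefree nonunits at a good curve $\gamma$, with $F,G$ coprime and $F_0\in(F,G)$. If $G'$ is a regular parameter, then $F_0'\in(F',G')$.}

Suppose not. Proposition \ref{exist} in $R$ supplies $E$ and $\Sigma$. Proposition \ref{obstruct} in $S$, applied to $E'$ and $\Sigma'$, supplies $T_0'$ and divisors $H_n'$. By Proposition \ref{exist} there is one set $T$ such that every $H_n$ has an exact $T$-link $H_n^*$. Then $(H_n^*)'$ is a $T'$-link of $H_n'$ for all $n$. This contradicts item 2 of Proposition \ref{obstruct}.

\textbf{Step 2:} \emph{Suppose $G'$ is a regular parameter, $h_1$ and $h_2$ are coprime to $G$, and $(h_1,G)=(h_2,G)$. Then $(h_1',G')=(h_2',G')$.}

Let $\nu(h)$ be the order of $h'$ in the discrete valuation ring $S_{\gamma'}/(G')$. It is additive on products. By Step 1, for squarefree $h$ it depends only on $(h,G)$. Write a general $h$ as a product of irreducibles $\pi_j$. By Lemma \ref{bertini} we can choose $q_j$ so that $\tilde h=\prod(\pi_j+q_jG)$ is squarefree. Then $(\tilde h,G)=(h,G)$, and $\nu(\tilde h)=\nu(h)$ factor by factor. So $\nu(h)$ always depends only on $(h,G)$.

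\textbf{Step 3:} \emph{Step 1 holds without the hypothesis on $G'$.}

Repeat the argument of Step 1. Enlarge $T$ by the finitely many curves on $W$, other than $\gamma$, whose images are singular points of $W'$. Step 2 shows that $(H_n^*)'$ is then an exact $T'$-link of $H_n'$. (At $\gamma'$ both local equations are units.) This contradicts item 1 of Proposition \ref{obstruct}.

\textbf{Step 4:} Let $\n$ and $\n'$ be the maximal ideals of $R_p$ and $S_{p'}$. We claim that for each nonzero nonunit $f$ and each $N$ there is a squarefree nonunit $\tilde f$ with
$$(\tilde f)+\n^N=(f)+\n^N,\qquad(\tilde f')+\n'^N=(f')+\n'^N.$$
Write $f=\prod\pi_j$. Take a squarefree $w$, coprime to $f$, with at least $N$ irreducible factors, so that $w\in\n^N$ and $w'\in\n'^N$. Choose $q_j$ so that $\tilde f=\prod(\pi_j+q_jw)$ is squarefree. By Step 3, $(\pi_j+q_jw)'$ and $\pi_j'$ generate the same ideal modulo $w'$. The claim follows.

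Now let $0\ne h\in(f,g)$. After removing a common factor and discarding trivial cases, $f$ and $g$ are coprime nonunits. For large $N$, Nakayama's lemma gives $(\tilde f,\tilde g)=(f,g)$ and $(\tilde f',\tilde g')=(f',g')$, and these ideals contain $\n^N$ and $\n'^N$ respectively. So $\tilde h\in(\tilde f,\tilde g)$. Step 3 gives $\tilde h'\in(f',g')$, and hence $h'\in(f',g')$.
\end{proof}

We recover addition and multiplication from pencils, as in the fundamental theorem of projective geometry.

\begin{thm}\label{psi}
For each good $p$ of height two there is an isomorphism $\psi_p:\widehat{R_p}\to\widehat{S_{p'}}$ such that $\psi_p(f)$ is a unit times $f'$ for all $f\in R_p$.
\end{thm}

\begin{proof}
Let $x,y\in R_p$ be coprime nonunits, and put $J=(x,y)$ and $J'=(x',y')$. Recall that $J'^n/J'^{n+1}$ is free over $S_{p'}/J'$ on the monomials in $x',y'$. For $a\in R_p$ we have $(y+ax,x)=(y,x)$. By Theorem \ref{member}, $(y+ax)'$ is therefore a unit times $y'+a^*x'$, and $a^*$ is unique modulo $J'$.

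From $(y+ax,y)=(ax,y)$ we get $(a^*,y')=(a',y')$. In particular $1^*$ is a unit, and we rescale $x'$ so that $1^*=1$. Now transfer the relations
$$(y+ax)(y+bx)\in\bigl(y(y+(a+b)x),\,x^2\bigr),\qquad(y+ax)(y+bx)\in\bigl((y+x)(y+abx),\,xy\bigr).$$
Comparing coefficients in $J'^2/J'^3$ gives $(a+b)^*\equiv a^*+b^*$ and $(ab)^*\equiv a^*b^*$. So $a\mapsto a^*$ is a ring homomorphism to $S_{p'}/J'$. Its kernel is $J$, since $a^*$ and $a'$ generate the same ideal modulo $J'$. It is onto, by the same construction for $\Phi^{-1}$. Call the resulting isomorphism $\theta_J$.

Let $J_1\subseteq J^2$ be another such ideal. Then $J_1'\subseteq J'^2$ by Theorem \ref{member}. The map $\theta_{J_1}$ sends $x$, $y$ and $y+ax$ to $ux'$, $vy'$ and $w(y'+a^*x')$, for units $u,v,w$. Working in $J'/J'^2$, we get $v\equiv w$ and $u\,\theta_{J_1}(a)\equiv wa^*$ modulo $J'$. The case $a=1$ gives $u\equiv v$. Hence $\theta_{J_1}$ induces $\theta_J$. Let $\psi_p$ be the inverse limit of these maps.
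\end{proof}

\section{Proof of Main Result}\label{proof}

In this section $\mathfrak c$, $\mathfrak d$ and $\Cl^0$ are those of Lemma \ref{ann} for $B$. Let $\Sigma$ be the finite set of height two primes $p$ of $R$ such that $A$ is singular at a prime over $p$, or $B$ is singular at a prime over $p'$. Our first goal is to show that $\Phi$ preserves principal divisors.

\begin{lem}\label{transfer}
Let $D$ be an effective admissible divisor with $D'=\dv\eta$. Let $\varphi\in K^\times$ have an admissible divisor on which no bad prime of $D$ lies. Suppose $\ord_P(\varphi-1)\ge\ord_PD$ for each component $P$ of $D$. Then $(\dv\varphi)'$ is trivial along $\eta$.
\end{lem}

\begin{proof}
Over the bad primes of $D'$, the element $1$ is a local equation. At a good height two prime on $D$, write $\varphi=f_1/f_2$ in lowest terms, and let $\varepsilon$ be an equation of $D$. Then $f_1$ and $f_2$ are coprime to $\varepsilon$ and congruent modulo $\varepsilon$. By Theorem \ref{member}, $(f_1',\eta)=(f_2',\eta)$. So a unit multiple of $f_1'/f_2'$ is the required local equation.
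\end{proof}

\begin{lem}\label{principal}
Let $0\ne a\in A$ have an admissible divisor on which no prime of $\Sigma$ lies. Then $(\dv a)'$ is principal.
\end{lem}

\begin{proof}
Choose a nonzero $e\in\mathfrak c$ that lies in the Jacobson radical of $B$, vanishes on the singular locus of $B$, and has an admissible divisor $E'$. Let $A_*$ be the semi-localization of $A$ at the components of $E$, the height one primes over $\Delta$, and the primes over the bad primes of $E$. For $j\ge2$ put
$$\mathcal G_j=\ker\bigl(A_*^\times\to(A_*/I_{jE}A_*)^\times\bigr).$$
Let $C_j\subseteq\Cl(B)$ be the group of classes of the divisors $(\dv\varphi)'$ with $\varphi\in\mathcal G_j$. By Lemma \ref{transfer}, these divisors are trivial along $e^j$.

We claim that $C_2=0$. Lemma \ref{lef} gives $C_2\cap\Cl^0=0$, so $C_2$ is finitely generated. Since $A_*$ is semi-local, $\mathcal G_2/\mathcal G_j\cong1+N$ for a nilpotent ideal $N$ in a $\Q$-algebra, and this group is divisible. Thus $C_2/C_j$ is finitely generated and divisible, so $C_2=C_j$ for all $j$. For any one divisorial ideal $I$ of $B$, item 2 of Lemma \ref{ann} shows that $e^{j-1}$ kills $\Ob(I)$ for large $j$. So Lemma \ref{lef} proves the claim.

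Now let $I$ be the ideal of $(\dv a)'$. It is principal at all primes of height at most two, so the annihilator of $\Ob(I)$ lies in no such prime. We can therefore choose $e_1$ in this annihilator, and $g$ in the Jacobson radical of $B$, such that $D'=\dv(ge_1)$ satisfies the following conditions. The divisor $D$ is admissible and has no component in common with $E$ or $\dv a$. No prime of $\Sigma$, and no bad prime of $E$ or of $\dv a$, lies on $D$.

Choose $\varphi\in I_{2E-D}$ that generates this ideal at the components of $D$ and at the primes of $A$ over the bad primes of $D$. At those primes $\varphi$ and $a\varphi$ generate $I_{-D}$. At the maximal ideals of $A_*$, the element $1$ generates $I_{-D}$. So for general $q$, both $1+q\varphi$ and $1+qa\varphi$ generate $I_{-D}$ at all these primes, and both lie in $\mathcal G_2$. Put
$$\varphi_1=\frac{a(1+q\varphi)}{1+qa\varphi},\qquad\text{so that}\qquad\varphi_1-1=\frac{a-1}{1+qa\varphi}.$$
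As $C_2=0$, the divisors $(\dv\varphi_1)'$ and $(\dv a)'$ have the same class. By Lemma \ref{transfer}, $(\dv\varphi_1)'$ is trivial along $ge_1$. By Lemma \ref{lef}, it is principal.
\end{proof}

For a good $p$ of height two and $n\ge1$, put
$$M_{p,n}=\widehat B\otimes_B\bigl(S_{p'}/p'^nS_{p'}\bigr).$$
Both $\widehat B$ and $\widehat{S_{p'}}$ map to this ring. By flatness the kernel of $\widehat B\to M_{p,n}$ is $p'^{(n)}\widehat B$, where the symbolic power is taken in $B$.

\begin{lem}\label{glue}
There is a ring homomorphism $\Psi:A\to\widehat B$ such that $\Psi(a)$ and $\psi_p(a)$ have the same image in $M_{p,n}$, for all $a\in A$, all good $p$ of height two, and all $n$.
\end{lem}

\begin{proof}
Let $\Pi$ be a finite set of good height two primes such that every maximal ideal of $B$ contains $p'$ for some $p\in\Pi$. Put $J_n=\bigcap_{p\in\Pi}p'^{(n)}\widehat B$. Each factor of $\widehat B$ is a domain, so $\bigcap J_n=0$ by Krull's intersection theorem. Choose $c\in\mathfrak d$ outside all $p'$ with $p\in\Pi$. Choose $x,y\in R$ lying in every $p\in\Pi$, with admissible divisors on which no prime of $\Sigma$ lies. We may arrange that no height one prime, and no height two prime in $\Delta$, contains both.

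Fix $a\in A$ and $n$. For general $q$ put
$$X=qx^n,\qquad Y=y^n,\qquad z=Y+aX,\qquad z_1=Y+X.$$
Lemma \ref{principal} applies to these four elements. It gives $X',Y',z',z_1'\in B$ defining the corresponding divisors.

At a good height two prime containing $X'$, Theorem \ref{member} gives $(z',X')=(z_1',X')$. Over a bad prime of $\dv X'$, the element $z'$ is a unit. So $z_1'/z'$ defines an element of $\Gamma(B/X'B)$. Likewise $z'/z_1'$ defines an element of $\Gamma(B/Y'B)$, because $z\in(z_1,Y)$ and $z_1'$ is a unit over the bad primes of $\dv Y'$. By (\ref{ob}) there are $s_1,s_2\in B$ with
$$s_1z'\equiv cz_1'\pmod{X'},\qquad s_2z_1'\equiv cz'\pmod{Y'}.$$

Let $p\in\Pi$ and $\psi=\psi_p$. Write $z'=w\psi(z)$ and $z_1'=w_1\psi(z_1)$, with units $w,w_1\in\widehat{S_{p'}}$. As $\psi(X),\psi(Y)$ is a regular sequence, the congruences become
$$s_1w\equiv cw_1\pmod{\psi(X)},\qquad s_2w_1\equiv cw\,\psi(a)\pmod{\psi(Y)}.$$
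Multiplying them, we find that $s(n)=s_1s_2\in B$ satisfies
$$s(n)\equiv c^2\psi_p(a)\pmod{p'^n\widehat{S_{p'}}}\qquad\text{for all }p\in\Pi.$$

Thus $s(n+1)-s(n)\in J_n$. By Chevalley's lemma, $s(n)$ converges to some $s\in\widehat B$, and $s-s(n)\in J_n$. So $\Psi(a)=s/c^2$ has the same image as $\psi_p(a)$ in $M_{p,n}$, for all $p\in\Pi$ and all $n$. Since $\bigcap J_n=0$, this property determines $\Psi(a)$ in $\widehat B[1/c]$. Hence $\Psi$ is a ring homomorphism.

Now $c^2\Psi(a)^j=c^2\Psi(a^j)\in\widehat B$ for all $j$, and $\widehat B$ is normal. Therefore $\Psi(a)\in\widehat B$. By uniqueness $\Psi$ does not change when $\Pi$ is enlarged, so the property holds for every good $p$.
\end{proof}

\begin{lem}\label{compat}
For a prime $\mathfrak Q$ of $\widehat B$, put $\Theta(\mathfrak Q)=\Phi(\Psi^{-1}(\mathfrak Q)\cap R)$. Then $\mathfrak Q\cap S\subseteq\Theta(\mathfrak Q)$.
\end{lem}

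\begin{proof}
Write $Q'=\mathfrak Q\cap S$, and note that $\Theta$ preserves inclusions. The case $Q=0$ is trivial. If $Q$ is good of height two, then Lemma \ref{glue} with $n=1$ gives $\Psi(Q)\subseteq\mathfrak Q$, as required.

Suppose $Q$ has height one. Shrinking $\mathfrak Q$, we may assume that it has height one. For $b\notin Q'$ in the maximal ideal of $S$, a minimal prime of $\mathfrak Q+b\widehat B$ has height two and contracts to a height two prime of $S$. Varying $b$ gives infinitely many such contractions. An element outside $\mathfrak Q$ lies in only finitely many height two primes containing $\mathfrak Q$. So $\Psi(Q)\subseteq\mathfrak Q$, provided the lemma is known over all but finitely many height two primes containing $Q'$. This settles the case where $Q$ is good of height one.

Suppose $Q$ has height at least two. Then $Q'$ is generated by elements $b$ outside the height one primes in $\Delta'$. Each such $b$ lies in a height one prime $\mathfrak P\subseteq\mathfrak Q$ with good contraction, so $b\in\Theta(\mathfrak P)\subseteq\Theta(\mathfrak Q)$. The remaining primes of height one now follow from the previous paragraph.
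\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
By Lemma \ref{compat}, $\Psi$ maps $\m$ into the Jacobson radical of $\widehat B$. So it extends by continuity to $\widehat A$. Exchanging $R$ and $S$ and using the maps $\psi_p^{-1}$, we obtain $\Psi_1:\widehat B\to\widehat A$.

By Lemma \ref{glue}, $\Psi_1$ induces a map $M_{p,n}\to\widehat A\otimes_AR_p/p^nR_p$ that restricts to $\psi_p^{-1}$ on $S_{p'}/p'^nS_{p'}$. So for $a\in A$, the elements $\Psi_1\Psi(a)$ and $a$ agree in all these rings, and hence they are equal. By continuity and symmetry, $\Psi$ and $\Psi_1$ are inverse isomorphisms. Lemma \ref{compat}, applied to both, gives $\Psi(\mathfrak P)\cap S=\Phi(\mathfrak P\cap R)$.

For uniqueness, let $\sigma$ be an automorphism of $\widehat A$ that preserves the contraction to $R$ of every prime. It permutes the minimal primes of the radical ideal $P\widehat A$ for each good $P$ of height one. So $\sigma(f)$ is a unit times $f$ whenever $f\in A$ has an admissible divisor. Take $a\in A$, and take $X,Y,z,z_1$ as in the proof of Lemma \ref{glue}. Write $\sigma(X)=uX$, $\sigma(Y)=vY$ and $\sigma(z)=wz$. As $X,Y$ is a regular sequence, $w\equiv v$ and $wa\equiv u\sigma(a)$ modulo $(X,Y)$. The same computation with $z_1$ gives $u\equiv v$. Hence $\sigma(a)\equiv a$ modulo $(x^n,y^n)$ for every $n$, so $\sigma(a)=a$. Since $\sigma$ is continuous, it is the identity.
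\end{proof}

\section{Maximal Ideal Spaces}\label{max}

We now prove the two assertions of Theorem \ref{MAX}. The earlier notation is released.

\begin{prop}
A nonempty Noetherian $T_1$ space $X$ of dimension at most two is the maximal ideal space of a regular Noetherian domain.
\end{prop}

\begin{proof}
Let $X_1,\dots,X_m$ be the two-dimensional components of $X$. Call the one-dimensional irreducible closed sets \emph{curves}. Take indeterminates over $\Q$ as follows: $T$; one $e_i$ for each $X_i$; one $t_C$ for each curve; two, $r_x$ and $s_x$, for each point; and one $a_{C,x}$ for each pair $x\in C$. Let $D$ be the ring generated by these and by the elements
$$b_{C,x}=(t_C-a_{C,x}r_x)/s_x .$$
For $x\in X$, the ring $D[1/s_y:y\ne x]$ is a localized polynomial ring in the same indeterminates, except that $b_{C,x}$ replaces $t_C$ whenever $x\in C$. Let $O_x$ be its localization at the prime generated by $r_x$, $s_x$ and the $e_i$ with $x\in X_i$. This is a regular Noetherian local ring. Let $P_x$ be its center on $D$. The \emph{zero set} of $f\in D$ is $\{x:f\in P_x\}$. The zero sets of $e_i$, $t_C$ and $s_x$ are $X_i$, $C$ and $\{x\}$.

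Call a finite set $F$ of points and curves \emph{full} if it contains:
\begin{itemize}
\item the components of $X_i\cap X_j$ for $i\ne j$;
\item the common points of any two of its curves;
\item the points of $C\cap X_i$, for $C\in F$ with $C\not\subseteq X_i$.
\end{itemize}
Every finite set lies in a full one. Let $D_F$ be generated by $T$, the $e_i$, and the generators whose indices lie in $F$. Then $D$ is the directed union of the Noetherian rings $D_F$.

For $x\in F$, the ring $O_x$ is a localization of a polynomial ring over $D_F$. The same holds if $x\notin F$ lies on no curve of $F$. Otherwise $x$ lies on exactly one curve $C\in F$, and $O_x$ is a localization of a polynomial ring over $D_F[r,s,a,b]/(t_C-ar-bs)$. In all cases $O_x$ is flat over $D_F$, and the primes of $D_F$ contained in $P_x$ extend to primes of $O_x$.

Let $x\notin F$. Then $P_x\cap D_F$ is the contraction of the prime of $D_F[1/s_y:y\in F]$ generated by those $t_C$ (with $C\in F$) and those $e_i$ that vanish at $x$. By fullness there are three possibilities for these generators: there are none; there is a single $e_i$; or they are one $t_C$ and the $e_i$ with $C\subseteq X_i$. In the last two cases the same elements generate a prime of $O_y$ for every $y\in X_i$, respectively $y\in C$, and no $s_z$ lies in that prime. So $P_x\cap D_F\subseteq P_y$ for all such $y$. Hence the zero set of a nonzero $f\in D_F$ is a finite union of points of $F$, curves of $F$ and sets $X_i$. Thus $x\mapsto P_x$ is a homeomorphism onto its image.

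Let $R$ be the localization of $D$ at the complement of $\bigcup P_x$. If an ideal of $D$ lies in no $P_x$, then finitely many of its elements $f_j$ have no common zero. A polynomial in $T$ lies in $P_x$ only if its coefficients do, so for large $N$ the element $\sum f_jT^{jN}$ has no zero. The maximal ideals of $R$ are therefore exactly the $P_xR$, with local rings $O_x$.

Finally, let $Q\subseteq P_x$ be a prime of $D$. Choose $F$ so that $Q_F=Q\cap D_F$ generates $QO_x$ and has the same common zeros in $X$ as $Q$. At each such zero $y$, the primes $Q_FO_y\subseteq QO_y$ both have the height of $Q_F$, so they are equal. Hence $QR=Q_FR$ is finitely generated, and $R$ is Noetherian by Cohen's theorem.
\end{proof}

In dimension three, Chevalley's lemma imposes a further condition on Noetherian spectra.

\begin{prop}
There is a Noetherian $T_1$ space of dimension three, with countably many points, that is not a subspace of any Noetherian spectrum.
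\end{prop}

\begin{proof}
Let $V$ be the set of finite sequences of natural numbers, and let $V_\sigma$ be the set of those that extend $\sigma$. For each $\sigma$, list the finite subsets of $V_\sigma$ as $B(\sigma,0),B(\sigma,1),\dots$. For an infinite sequence $\beta$ with initial segments $\beta|n$, put
$$U_\beta=\bigcup_{n}\bigl(\{\beta|n\}\cup B(\beta|n,\beta(n))\bigr).$$
For each $n$, all but finitely many elements of $U_\beta$ lie in $V_{\beta|n}$. So the sets $U_\beta$ are infinite and have pairwise finite intersections. Also, no $V_\sigma$ is covered by a finite set and finitely many $U_\beta$.

Let $X=\{w\}\cup(V\times\mathbb N)$, and put
$$C_v=\{w\}\cup(\{v\}\times\mathbb N),\qquad Z_\beta=\bigcup_{v\in U_\beta}C_v .$$
Declare the proper closed sets to be the finite unions of points, sets $C_v$ and sets $Z_\beta$. Then $X$ is an irreducible Noetherian $T_1$ space of dimension three, and $\bigcup_{v\in V_\sigma}C_v$ is dense for every $\sigma$.

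Suppose $X$ is a subspace of $\Spec R$, with $R$ Noetherian. We may assume that $R$ is a domain in which $X$ is dense. Let $P_v\subseteq w$ be the prime ideal of $C_v$, and let $(\widehat R,\n)$ be the completion of $R_w$. Put
$$\mathfrak a_\sigma=\bigcap_{v\in V_\sigma}P_v\widehat R .$$
By density, $\mathfrak a_\sigma\cap R=0$. Choose $\sigma$ so that $\mathfrak a=\mathfrak a_\sigma$ is maximal among these ideals. Then $\mathfrak a_\tau=\mathfrak a$ for all $\tau$ extending $\sigma$. By Chevalley's lemma, for each such $\tau$ and each $n$ there is $j$ with
$$\bigcap_{v\in B(\tau,j)}P_v\widehat R\subseteq\mathfrak a+\n^n .$$
Extend $\sigma$ to an infinite sequence $\beta$ by choosing $\beta(n)$ to be such a $j$ for $\tau=\beta|n$. An element of $R$ vanishing on $Z_\beta$ then lies in $\bigcap_n(\mathfrak a+\n^n)=\mathfrak a$, so it is zero. Thus $Z_\beta$ is dense in $X$, although it is a proper closed subset. This is a contradiction.
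\end{proof}

\end{document}
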